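\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\mm}{\mathrm{m}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}

\title[Prescribed torsion with exponential growth]{Prescribed homology torsion with exponential growth in covers of hyperbolic manifolds}
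\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every prime \(p\), every closed hyperbolic \(3\)-manifold has a tower of finite covers whose injectivity radius tends to infinity and in which the \(p\)-primary torsion of the first homology grows exponentially in the volume. More generally, every sufficiently large cyclic group \(\Z/\ell\Z\) embeds in the homology of an arbitrarily deep cover of volume at most \(C \log \ell\), where \(C\) does not depend on the depth. It also follows that the torsion bound of Bader, Gelander, and Sauer is attained up to a constant by every finite abelian group, in every dimension \(n \ge 4\) and all degrees from \(1\) to \(n-2\).
\end{abstract}

\maketitle

\section{Introduction}

The torsion in the homology of a hyperbolic manifold is closely tied to its volume. Outside dimension three there is a general upper bound.

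\begin{theorem}[\cite{BGS20}] \label{theorem: BGS}
Let \(n \ge 4\). All closed hyperbolic \(n\)-manifolds \(M\) satisfy \(\log |\tors H_i(M;\Z)| \le C_n \vol(M)\) in all degrees, where \(C_n\) depends only on \(n\).
\end{theorem}

For covers \(M_j\) of a closed hyperbolic \(3\)-manifold with injectivity radius tending to infinity, L\^e (\cite{Le18}) proved that
\begin{equation} \label{eq: Le}
\limsup_{j \to \infty} \frac{\log |\tors H_1(M_j;\Z)|}{\vol(M_j)} \le \frac{1}{6\pi}.
\end{equation}
Conjectures of Bergeron--Venkatesh (\cite{BV13}), L\^e, and L\"uck predict equality for suitable towers. Some restriction on the tower is needed, at least in the cusped case (\cite{Guo26}).

Lower bounds are harder to obtain. Sun (\cite{Sun15}, see also \cite{CG20}) showed that every finite abelian group is a direct summand of the homology of some finite cover, with no estimate for the degree. Liu (\cite{Liu19}) built exhausting towers with exponential torsion growth, in which the injectivity radius is controlled at a base point. Ascari--Fruchter (\cite{AF25}) built non-normal chains with exponential growth at every prime for graphs of free groups. Alexandrov (\cite{Ale25}) showed that Theorem~\ref{theorem: BGS} is sharp by exhibiting cyclic covers with exponentially large \(2\)-torsion; these covers have bounded injectivity radius. We know of no sequence in the literature for which the left-hand side of~\eqref{eq: Le} is shown to be positive.

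We will prove that it can be positive, and that one may choose the group responsible for the growth. Let \(\rk A\) denote the least number of generators of \(A\).

\begin{theorem} \label{theorem: main}
For every closed hyperbolic \(3\)-manifold \(M\) there is a constant \(C = C(M)\) with the following property. For every finite cover \(M'\) of \(M\) there is a constant \(K = K(M')\) such that every finite abelian group \(A \ne 0\) embeds in \(H_1(M_A;\Z)\) for some connected finite cover \(M_A\) of \(M'\) with
\[\vol(M_A) \le C \log |A| + K \rk A.\]
\end{theorem}

The essential point is that \(C\) does not depend on \(M'\).

\begin{corollary} \label{corollary: tower}
Let \(M\) be a closed hyperbolic \(3\)-manifold. There is \(c > 0\) such that for every prime \(p\) there is a tower of finite covers \(M \leftarrow M_1 \leftarrow M_2 \leftarrow \cdots\) with the following properties:
\begin{itemize}
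\item every finite cover of \(M\) is covered by some \(M_j\), so that the injectivity radius of \(M_j\) tends to infinity;
\item \(H_1(M_j;\Z)\) contains a cyclic \(p\)-group of order at least \(e^{c \vol(M_j)}\).
\end{itemize}
\end{corollary}

The powers of \(p\) may be replaced by any infinite set of positive integers. We also obtain a converse to Theorem~\ref{theorem: BGS}, which extends the result of \cite{Ale25} from the groups \((\Z/2\Z)^k\) to all finite abelian groups.

\begin{corollary} \label{corollary: all dimensions}
Let \(M\) be a closed arithmetic hyperbolic \(n\)-manifold of simplest type, \(n \ge 3\). There is \(C > 0\) such that every finite abelian group \(A \ne 0\) embeds in \(H_i(M_A;\Z)\) for all \(i = 1, \dots, n-2\), where \(M_A\) is a connected cover of \(M\) of degree at most \(C \log |A|\).
\end{corollary}

By~\eqref{eq: Le} and Theorem~\ref{theorem: BGS}, the logarithmic order of these bounds is optimal. We do not reach the constant \(6\pi\). Our covers are not claimed to be regular or congruence covers, so the conjectures above are not settled here.

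The proof treats covers as linear circuits. Cutting a cover along a surface gives a linear relation between the homology classes on the two sides, and gluing such pieces composes the relations. We first find one piece whose relation has height proportional to its volume. We then show that every symplectic matrix comes from some piece, with no control on the volume. Finally, we combine many copies of the first piece with few of the others to compute a non-zero multiple of any given integer.

\subsection*{Structure of the paper}

Section~\ref{section: preliminaries} lists the known results that we use. In Section~\ref{section: main proof}, the theorem and its corollaries are reduced to three lemmas, one for each of the steps just described. These lemmas are proved in Sections~\ref{section: transfer}, \ref{section: gates}, and~\ref{section: cost}.

\section{Preliminaries}
\label{section: preliminaries}

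\subsection{Subgroups of hyperbolic \texorpdfstring{\(3\)}{3}-manifold groups}

Let \(\HH^3/\Gamma\) be a closed oriented hyperbolic \(3\)-manifold. We need the following facts.

\begin{enumerate}
\item[(G1)] Some finite cover fibres over the circle with pseudo-Anosov monodromy. Suppose that \(G < \Gamma\) is finitely generated and has non-empty domain of discontinuity. Then every compact subset of \(\HH^3/G\) embeds in \(\HH^3/\Gamma'\) for some finite-index subgroup \(\Gamma' \supseteq G\) that retracts onto \(G\) (\cite{Ago13, HW08}, see \cite{AFW15}).
\item[(G2)] Every round annulus in the sphere at infinity contains an essential curve which is the limit set of a closed quasi-Fuchsian surface subgroup of \(\Gamma\) (\cite{KM12}).
\item[(G3)] Let \(x, y \in \CC\) and \(\delta > 0\). For all sufficiently small \(\kappa \in \CC^*\), the group \(\Gamma\) contains a map \(z \mapsto y' + \kappa'/(z - x')\) with \(|x'-x|\), \(|y'-y|\), and \(|\kappa'/\kappa - 1|\) less than \(\delta\). This is the mixing of the frame flow, written in Bruhat coordinates.
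\end{enumerate}
We also use the combination theorems of Klein and Maskit (\cite{Mas88}).

\subsection{Nearly geodesic surfaces}

An \emph{\((R,\varepsilon)\)-surface} is a compact oriented surface mapped to \(\HH^3/\Gamma\), with a pants decomposition whose complex half-lengths are within \(\varepsilon\) of \(R/2\) and whose shears are within \(\varepsilon/R\) of \(1\) (see \cite{KM12}). The \emph{feet} of a pair of pants on a cuff are the directions of its two seams there.

\begin{theorem}[{\cite{LM15}, \cite[Theorem~2.3]{LS18}}] \label{theorem: LM}
Let \(\varepsilon\) be sufficiently small and then let \(R\) be sufficiently large. Let \(\mathcal{L}\) be a null-homologous union of oriented closed geodesics with complex lengths within \(2\varepsilon\) of \(R\). Then the union of two copies of \(\mathcal{L}\) bounds an \((R,\varepsilon)\)-surface. On each boundary component, the position of a foot can be prescribed up to \(\varepsilon/R\).
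\end{theorem}

Taking two copies removes the additive \(\Z/2\Z\)-valued obstruction in the cited statement.

The \emph{model} of an \((R,\varepsilon)\)-surface is the Fuchsian surface with half-lengths \(R/2\) and shears \(1\). We frame each cuff of each pair of pants by its tangent vector and by the normal field that passes through the feet and turns slowly at a constant rate. The following statement is the local form of the theorem of Kahn--Markovic.

\begin{theorem}[{\cite[Section~2 and Appendix]{KW21}}] \label{theorem: KW}
Let \(D, \delta > 0\). If \(\varepsilon\) is sufficiently small and \(R\) is a sufficiently large even integer, then the following holds for every closed \((R,\varepsilon)\)-surface. In the universal covers, the natural equivariant map from the framed cuffs of the model to the framed cuffs of the surface changes the relative position of any two frames at distance at most \(D\) by less than \(\delta\).
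\end{theorem}

\subsection{Mahler measure}

The \emph{Mahler measure} \(\mm(P)\) of a non-zero Laurent polynomial \(P \in \CC[\Z^b]\) is the mean of \(\log|P|\) over the unit torus. It is additive, and it is unchanged by injective homomorphisms \(\Z^b \to \Z^{b'}\). For a homomorphism \(\psi \colon \Z^b \to \Z\), let \(P_\psi\) be the sum of the terms of \(P\) on which \(\psi\) is minimal. Jensen's formula gives \(\mm(P) \ge \mm(P_\psi)\).

For \(T \in \GL_b(\Q)\), the \emph{height} \(h(T)\) is the Mahler measure of the primitive integral multiple of its characteristic polynomial. It equals the sum of the logarithmic Weil heights of the eigenvalues, so \(h(T^m) = |m|\, h(T)\).

\begin{enumerate}
\item[(M1)] For \(\xi \colon \Z^b \to \Z\), let \(\langle \xi \rangle\) be the least norm of a non-zero element of \(\ker \xi\). The Mahler measure of the image of \(P\) under \(g \mapsto t^{\xi(g)}\) tends to \(\mm(P)\) as \(\langle \xi \rangle \to \infty\) (\cite{Law83}).
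\item[(M2)] There is an absolute constant \(C_0\) such that
\[\mathbb{E} \log \Bigl\| \sum z_j v_j \Bigr\| \ge \frac12 \log \sum \|v_j\|^2 - C_0\]
for vectors \(v_j\) in a Hilbert space and independent \(z_j\), uniformly distributed on the unit circle (\cite{Ull88}).
\item[(M3)] For every \(h' < h(T)\) there is a finite set \(\mathcal{D} \subset \Z^b\) such that
\[|\mathcal{D} + T\mathcal{D} + \dots + T^{n-1}\mathcal{D}| \ge e^{nh'} \quad \text{for all } n.\]
This is the algebraic Yuzvinski formula (\cite{GV15}), together with submultiplicativity of the left-hand side.
\end{enumerate}

Let \(N\) be a closed oriented \(3\)-manifold with \(b_1(N) \ge 2\), and let \(\Delta \in \Z[H_1(N)/\tors]\) be its Alexander polynomial.

\begin{enumerate}
\item[(M4)] If \(N\) is a pseudo-Anosov mapping torus, then, up to a unit, \(\Delta\) is a product over the primitive closed orbits \(\gamma\) of the suspension flow. The factor of \(\gamma\) is a power series in \([\gamma]\) with constant term \(1\). It equals \(1 - [\gamma]\) if \(\gamma\) is non-singular and its return map preserves each half-leaf (\cite{Fri83}, \cite[Section~2]{Liu20}).
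\item[(M5)] Let \(g \mapsto \chi(g) t^{\theta(g)}\) be a character of \(H_1(N)/\tors\) with \(\theta \ne 0\) and \(\chi(g) \in \CC^*\). If the image of \(\Delta\) is non-zero, then it is the Reidemeister torsion of \(N\) with these coefficients (\cite{Tur01}). In particular, the twisted module \(H_1(N;\CC[t^{\pm1}])\) is a torsion module, and the image of \(\Delta\) divides its order.
\end{enumerate}

\section{Proof of Theorem~\ref{theorem: main}}
\label{section: main proof}

We may assume that \(M\) is oriented. If a closed oriented \(3\)-manifold is cut along an oriented surface \(S\), the boundary consists of two copies of \(S\). We call the copy facing the positive side the \emph{input} and the other copy the \emph{output}. For \(x \in H_1(S;\Q)\) we write \(x^\inn\) and \(x^\out\) for the corresponding classes in the cut manifold \(X\), and we put
\[L(X) = \{(x,y) \mid x^\inn = y^\out \text{ in } H_1(X;\Q)\}.\]
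By duality, \(L(X)\) is Lagrangian for \(\omega \oplus (-\omega)\), where \(\omega\) is the intersection form of \(S\).

\subsection{The transfer matrix}

The first lemma is proved in Section~\ref{section: transfer}.

\begin{lemma} \label{lemma: transfer}
There is a finite cover \(M_0\) of \(M\) with the following property. Every finite cover \(M'\) of \(M\) has a finite cover \(N\) containing a closed oriented embedded surface \(S\), possibly disconnected, such that:
\begin{itemize}
\item the components of \(S\) are quasi-Fuchsian;
\item if \(W\) is \(N\) cut along \(S\), then \(L(W)\) contains the graph of some \(T \in \Sp(E)\), where \(E \subseteq H_1(S;\Q)\) is a symplectic subspace;
\item \(h(T) \ge \vol(N)/\vol(M_0)\).
\end{itemize}
\end{lemma}

We put \(C = 9\vol(M_0)\) and fix \(M'\), \(N\), \(S\), \(E\), and \(T\). The letter \(K\) will denote various constants that depend on these choices but not on \(A\).

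\subsection{Pieces}

Let \(\bar S\) be the disjoint union of four copies of \(S\). We regard \(E\) as a symplectic subspace of \(H_1(\bar S;\Q)\) by means of \(x \mapsto (x,x,-x,-x)\).

A \emph{\(k\)-piece} is a finite cover of \(N\), possibly disconnected, cut along \(k\) disjoint numbered copies of \(\bar S\). Each component of these copies is required to be a degree one lift of the corresponding component of \(S\). We also allow a bare copy of \(\bar S\), serving as both input and output, as a \(1\)-piece of volume zero.

We may take disjoint unions of pieces, renumber their outputs, and glue an output to an input. Gluing all outputs to inputs gives a finite cover of \(N\). If the outputs of \(X\) are glued to the inputs of \(X'\), the relation of the new piece contains the composition of \(L(X)\) and \(L(X')\). Four copies of \(W\) form a \(1\)-piece of volume \(4\vol(N)\) whose relation contains the graph of \(T\).

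The second lemma is proved in Section~\ref{section: gates}.

\begin{lemma} \label{lemma: gates}
\leavevmode
\begin{enumerate}
\item For every \(k\) and every \(v \in E^k\) there is a \(k\)-piece \(X\) with
\[L(X) \supseteq \{(x, x + tv) \mid x \in E^k,\ \omega(x,v) = 0,\ t \in \Q\}.\]
\item There is a connected \(2\)-piece whose relation is the identity.
\end{enumerate}
\end{lemma}

\subsection{The cost of a matrix}

Fix \(e, f \in E\) with \(\omega(e,f) = 1\), and let \(E_0\) be their span. We write elements of \(E_0^k\) as \(xe + \eta f\) with \(x, \eta \in \Q^k\). A \(k\)-piece \(X\) \emph{computes} a rational \(k \times k\) matrix \(P\) if, for some matrix \(B\),
\begin{equation} \label{eq: computes}
\bigl(xe + (P^t\eta) f,\ (Px + B\eta)e + \eta f\bigr) \in L(X) \quad \text{for all } x, \eta \in \Q^k.
\end{equation}
Let \(\cost(P)\) be the least volume of such a piece. Rational numbers are regarded as \(1 \times 1\) matrices. The third lemma is proved in Section~\ref{section: cost}.

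\begin{lemma} \label{lemma: cost}
For every integer \(j \ge 1\) there is \(K\) with the following property. Every integer \(\ell \ge 1\) is a product of coprime integers \(\ell_1, \ell_2\) for which there are rational numbers \(w_i > 0\) such that \(\ell_i\) divides the numerator of \(w_i\) and
\[\cost(1 + jw_i) \le C \log \ell_i + K.\]
\end{lemma}

\subsection{Closing up}

Let \(\pr \colon H_1(\bar S;\Q) \to E_0\) be the orthogonal projection. The groups \(\Lambda_0 = \pr H_1(\bar S;\Z)\) and \(\Lambda_1 = E_0 \cap H_1(\bar S;\Z)\) are lattices in \(E_0\). Choose \(j\) with \(j\Lambda_0 \subseteq \Lambda_1\).

Apply Lemma~\ref{lemma: cost} to the orders of the cyclic factors of \(A\). This gives \(A = \bigoplus_{i=1}^{k} \Z/\ell_i\Z\) with \(k = 2\rk A\), and \(1\)-pieces computing the numbers \(z_i = 1 + jw_i\). Take their disjoint union and discard its closed components. For \(i = 1, \dots, k-1\) in turn, attach the connected piece of Lemma~\ref{lemma: gates}(2) to the outputs \(i\) and \(i+1\). Call the resulting \(k\)-piece \(X\). Gluing each output of \(X\) to the input with the same number gives a connected cover \(M_A\) of \(N\) with
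\[\vol(M_A) \le C\log|A| + K \rk A.\]

The relation \(L(X)\) contains the graph of \(g = \bigoplus g_i\), where \(g_i \in \Sp(E_0)\) has eigenvalues \(z_i^{\pm1} \ne 1\). Every \((x,y) \in L(X)\) is orthogonal to this graph, and hence satisfies \(\pr y = g \pr x\). So there is a linear map \(\pi \colon H_1(X;\Q) \to E_0^k\) with
\[\pi(x^\inn) = g \pr x \quad \text{and} \quad \pi(x^\out) = \pr x.\]

By the Mayer--Vietoris sequence, the quotient of \(H_1(X;\Z)\) by all integral classes \(x^\inn - x^\out\) embeds in \(H_1(M_A;\Z)\). The image \(A'\) of \(\Lambda_1^k\) in this quotient is finite, because \(x = gx\) in \(H_1(M_A;\Q)\) for \(x \in E_0^k\) and \(g - 1\) is invertible. The map \(\pi\) sends \(A'\) onto \(\bigoplus A_i\), where \(A_i\) is the image of \(\Lambda_1\) in \(E_0/(g_i - 1)\Lambda_0\).

Let \(n_i\) be the exponent of \(A_i\). Then \(n_i j (g_i - 1)^{-1}\) maps \(\Lambda_0\) to itself, so its rational eigenvalue \(n_i/w_i\) is an integer. Hence \(\ell_i\) divides \(n_i\). Thus \(A\) is a subquotient of the finite abelian group \(A'\), and is therefore isomorphic to a subgroup of it. This proves the theorem. \qed

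\subsection{The corollaries}

\begin{proof}[Proof of Corollary~\ref{corollary: tower}]
Enumerate the finite covers of \(M\). Let \(M'\) be a common cover of the previous term of the tower and of the \(j\)-th cover in the list. Choose \(a\) with \(K(M') \le C\log p^a\), and let \(M_j = M_A\) for \(A = \Z/p^a\Z\). The assertion holds with \(c = 1/(2C)\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary: all dimensions}]
We use the induction on dimension from \cite{Ale25}. By \cite{BHW11}, a cocompact arithmetic lattice of simplest type virtually retracts onto a finite-index subgroup of the stabiliser of a rational hyperplane, and this subgroup is again of simplest type. Repeating this and taking preimages, we obtain retractions \(\Gamma_n \to \Gamma_{n-1} \to \dots \to \Gamma_3\). Here \(\Gamma_m\) is the group of a closed orientable hyperbolic \(m\)-manifold, and \(\Gamma_n\) has finite index in \(\pi_1 M\).

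Since \(\rk A \le \log_2 |A|\), Theorem~\ref{theorem: main} gives \(\Gamma_3' \subseteq \Gamma_3\) of index \(O(\log|A|)\) with \(A \subseteq H_1(\Gamma_3';\Z)\). Its preimage \(\Gamma_m' \subseteq \Gamma_m\) has the same index and retracts onto \(\Gamma_3'\). By Poincar\'e duality, \(A\) embeds in \(\tors H_{m-2}(\Gamma_m';\Z) \cong \tors H_1(\Gamma_m';\Z)\). Finally, \(\Gamma_n'\) retracts onto \(\Gamma_m'\) for each \(m = 3, \dots, n\).
\end{proof}

\section{Proof of Lemma~\ref{lemma: transfer}}
\label{section: transfer}

Hadari (\cite{Had20}) and Liu (\cite{Liu20}) found homological eigenvalues off the unit circle by isolating families of closed orbits on faces of a polytope. We isolate a free horseshoe in this way. Its contribution to the Mahler measure turns out to be linear in the degree of all suitable further covers.

By (G1), we may assume that \(M = \HH^3/\Gamma\) is a pseudo-Anosov mapping torus, with fibred class \(\phi \colon \Gamma \to \Z\). The fibration lifts to a coarsely Lipschitz function \(\Phi \colon \HH^3 \to \R\) with \(\Phi(gx) = \Phi(x) + \phi(g)\), which increases at unit speed along the suspension flow. Hence the flow lines are uniform quasi-geodesics. An element \(g\) with \(\phi(g) > 0\) preserves at most one flow line. Fix an integer \(d\) with
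\[\tfrac12 \log (d/e) - C_0 \ge 2.\]

\subsection{The horseshoe}

The space of flow lines is the universal cover of the fibre. Choose a rectangle in it with no singular points, and \(d\) distinct periodic points in its interior. Let \(b_1, \dots, b_d \in \Gamma\) fix these points and their half-leaves, with \(\phi(b_i) > 0\). The axes of the \(b_i\) have \(2d\) distinct endpoints. For large \(n\), the elements \(a_i = b_i^n\) generate a Schottky group \(F\), with round discs \(D_i^{\pm}\) that shrink to these endpoints.

Each \(a_i\) maps a thin horizontal strip of the rectangle affinely onto a thin vertical strip. So every positive word in the \(a_i\) fixes a point of the rectangle together with its half-leaves.

No other cyclically reduced word represents a positively oriented closed orbit. Indeed, after a cyclic permutation such a word begins with some \(a_i^{-1}\). Fix \(o \in \HH^3\). The axis of the word passes first near \(o\) and then near \(a_i^{-1}o\), at distances bounded independently of \(n\). A flow line preserved by the word would do the same. For large \(n\) this is impossible, since \(\Phi(a_i^{-1}o) = \Phi(o) - n\phi(b_i)\).

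By (G1), we may replace \(\Gamma\) by a finite-index subgroup so that there is a retraction \(r \colon \Gamma \to F\).

\begin{lemma} \label{lemma: face}
There are a finite-index subgroup \(\Gamma_0 \supseteq F\) and a homomorphism \(\psi \colon \Gamma_0 \to \Z\) that vanishes on \(F\) and is positive on every closed orbit of \(\HH^3/\Gamma_0\) that is not conjugate into \(F\).
\end{lemma}

\begin{proof}
By (G2), there are quasi-Fuchsian surface groups \(\Sigma_i < \Gamma\) whose limit circles lie in thin annuli surrounding the discs \(D_i^+\). Let \(P_i\) be a \(\Sigma_i\)-invariant co-oriented plane in the convex hull of the limit circle. We call the \(F\)-translates of the \(P_i\) the \emph{model walls}.

The planes \(P_i\) and \(a_i^{-1}P_i\) bound a fundamental domain for \(F\). Let \(U_0\) be the function equal to \(\phi(g)\) on the \(g\)-translate of this domain. It jumps by \(\phi(a_i)\) across each translate of \(P_i\). Let \(Y\) be the convex hull of the limit set of \(F\), and let \(\varpi\) be the nearest point projection to \(Y\). The fundamental domain has bounded projection, so \(U_0 - \Phi \circ \varpi\) is bounded.

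If the endpoints of a flow segment have distant projections to \(Y\), then the segment passes near both projections and stays near \(Y\) in between. Hence there are constants \(R_1\) and \(C_1\) such that, along every flow segment,
\begin{equation} \label{eq: model}
\text{(increment of \(U_0\))} \le \text{(time spent within distance \(R_1\) of \(Y\))} + C_1.
\end{equation}
Let \(R_2\) bound the diameter of flow segments of duration \(C_1 + 1\), and let \(R_3 > 2(R_1 + R_2)\).

Choose closed neighbourhoods \(B_i\) of the limit circles in \(\HH^3 \cup S^2\) with the following two properties. Their \(F\)-translates are pairwise disjoint. Each \(B_i\) is at distance more than \(R_3\) from \(Y\) and from every model wall other than \(P_i\). Replace \(\Sigma_i\) by a finite-index subgroup whose non-trivial elements map the complement of \(B_i\) into \(B_i\). Let \(G\) be generated by \(F\) and the \(\Sigma_i\).

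The \(F\)-conjugates of the \(\Sigma_i\) play ping-pong on the \(F\)-translates of the \(B_i\). Consequently, every \(G\)-translate of \(Y\) other than \(Y\), and every \(G\)-translate of a \(P_i\) other than a model wall, lies in an \(F\)-translate of some \(B_i\). By (G1), choose \(\Gamma_0 \supseteq G\) so that the \(R_3\)-neighbourhood of the images of \(Y\) and the \(P_i\) in \(\HH^3/G\) embeds in \(\HH^3/\Gamma_0\). Call the \(\Gamma_0\)-translates of the \(P_i\) \emph{walls}. Then the following hold.
\begin{enumerate}
\item[(a)] The \(R_3\)-neighbourhood of \(Y\) meets only model walls, and it meets no other \(\Gamma_0\)-translate of \(Y\).
\item[(b)] Every set of diameter at most \(R_2\) has a \(\Gamma_0\)-translate that meets only model walls.
\end{enumerate}

Only (b) needs an explanation. We may assume that the set meets \(P_i\) and a second wall. All the walls it meets are \(G\)-translates of model walls. Applying an element of \(\Sigma_i\), we arrange that the second wall is a model wall or lies in one of the ping-pong sets other than \(B_i\). The latter case is excluded, since those sets are far from \(P_i\). The set therefore meets two model walls. It then misses all the ping-pong sets, and (b) follows.

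Let \(U\) be the function on \(\HH^3\) that jumps by \(\phi(a_i)\) across each \(\Gamma_0\)-translate of \(P_i\). It satisfies \(U(gx) = U(x) + u(g)\) for a homomorphism \(u \colon \Gamma_0 \to \Z\), and \(u = \phi\) on \(F\) by~(a). Put \(\psi = \phi - u\).

For a flow segment \(I\) of duration \(|I|\), let \(\tau(I)\) be the time it spends at distance more than \(R_1\) from \(\Gamma_0 Y\). Suppose that \(\tau(I) \le C_1 + 1\). Then \(I\) either stays within \(R_1 + R_2\) of a single translate of \(Y\), or has diameter at most \(R_2\). By (a), (b), and~\eqref{eq: model}, the increment of \(U\) along \(I\) is at most \(|I| - \tau(I) + C_1\).

Let \(\gamma\) be a closed orbit. If \(\tau(\gamma) = 0\), then \(\gamma\) is conjugate into \(F\). Otherwise, traverse \(\gamma\) \(k\) times and divide the path into segments with \(\tau = C_1 + 1\) and one remaining segment. This gives
\[k\, u(\gamma) \le k\, \phi(\gamma) - \Bigl\lfloor \frac{k\, \tau(\gamma)}{C_1 + 1} \Bigr\rfloor + C_1.\]
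Letting \(k \to \infty\), we get \(\psi(\gamma) > 0\).
\end{proof}

We put \(M_0 = \HH^3/\Gamma_0\).

\subsection{The Alexander polynomial of a deep cover}

Given \(M'\), choose a finite-index normal subgroup \(\Gamma'\) of \(\Gamma_0\) inside \(\pi_1 M'\). Put \(\Gamma_1 = \Gamma' \cap r^{-1}(\Gamma')\). This group is normal in \(\Gamma_0\) and retracts onto \(F \cap \Gamma_1\). Let \(\Delta\) be the Alexander polynomial of \(N_1 = \HH^3/\Gamma_1\), normalised as in (M4). We claim that
\begin{equation} \label{eq: Mahler}
\mm(\Delta) \ge 2\,[\Gamma_0 : \Gamma_1].
\end{equation}

Consider the directed graph with vertex set \(\Gamma_0/\Gamma_1\) and edges \(g \to ga_i\). As \(F\) is a retract of \(\Gamma_0\), distinct primitive positive cyclic words give distinct primitive orbits of \(M_0\). So the primitive orbits of \(N_1\) on which \(\psi\) vanishes correspond to the primitive directed cycles of this graph. By (M4) and Lemma~\ref{lemma: face}, we have \(\Delta_\psi = \prod (1 - [\gamma])\), the product being taken over these cycles.

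Take a component of the graph, with \(\nu\) vertices. Its fundamental group is a conjugate of \(F \cap \Gamma_1\), so its first homology injects into \(H_1(N_1)/\tors\). Hence its factor in \(\Delta_\psi\) has the same Mahler measure as \(\det(1 - J)\), where \(J\) is its adjacency matrix with an independent variable on each edge. Passing to the terms of top degree gives \(\mm(\det(1-J)) \ge \mm(\det J)\).

The polynomial \(\det J\) is linear in the variables of each row. We apply (M2) to one row at a time, in the \(L^2\)-space of the remaining variables, and obtain
\[\mm(\det J) \ge \log \|\det J\|_2 - C_0 \nu.\]
The number \(\|\det J\|_2^2\) is the permanent of the unweighted adjacency matrix, whose row and column sums equal \(d\). By the van der Waerden inequality (\cite{Ego81}), it is at least \((d/e)^\nu\). Thus \(\mm(\det J) \ge 2\nu\), and summing over the components proves~\eqref{eq: Mahler}.

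\subsection{Passing to one variable}

Let \(\psi' \colon \Gamma_0 \to \Z\) be the composition of \(r\) with the homomorphism sending \(a_1\) to \(0\) and the other \(a_i\) to \(1\). For \(\theta = k\psi + \psi'\) with \(k\) large, we have
\[\Delta_\theta = (\Delta_\psi)_{\psi'} = \prod_{i=1}^{l} (1 - [\gamma_i]),\]
where the \(\gamma_i\) are the lifts of the orbit \(a_1\). This is not a monomial. By (M4), the non-zero class \(\theta\) is therefore not fibred on \(N_1\), and so it is not fibred on any finite cover.

For \(\xi \colon H_1(N_1) \to \Z\), let \(\Delta(t,s)\) be the image of \(\Delta\) under \(g \mapsto t^{\theta(g)}s^{\xi(g)}\). For fixed \(\xi\) and large \(n\) we have \(\langle \theta + n\xi \rangle \ge \langle \xi \rangle\). Also \(\mm(\Delta(t,t^n)) \to \mm(\Delta(t,s))\) by (M1). So (M1) allows us to choose \(\xi\) with all \(\xi(\gamma_i) \ne 0\) and
\[\mm(\Delta(t,s)) > [\Gamma_0 : \Gamma_1].\]

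For a large prime \(q\), let \(D_q(t) \in \Z[t^{\pm1}]\) be the product of \(\Delta(t,\zeta)\) over the primitive \(q\)-th roots of unity \(\zeta\). Its lowest coefficient is \(q^l\), so its content divides \(q^l\). The greatest common divisor of the coefficients of \(\Delta(t,s)\), viewed as a polynomial in \(t\), is a product of cyclotomic polynomials in \(s\). After dividing by it, \(\mm(\Delta(\cdot,\zeta))\) becomes a continuous function on the unit circle. Hence \(\mm(D_q)/q \to \mm(\Delta(t,s))\). We fix \(q\) so large that the primitive part of \(D_q\) has Mahler measure at least \(q\,[\Gamma_0 : \Gamma_1]\).

Let \(N\) be the cyclic cover of \(N_1\) defined by \(\xi\) modulo \(q\). Then \(q\,[\Gamma_0:\Gamma_1] = \vol(N)/\vol(M_0)\). The module \(H_1(N;\CC[t^{\pm1}])\) defined by \(\theta\) is the direct sum of the twisted modules of \(N_1\) over all \(q\)-th roots of unity. By (M5), the order of its torsion submodule is divisible by \(D_q\).

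Let \(S \subset N\) be an incompressible surface dual to \(\theta\), with no null-homologous components. If one component were a fibre, the others would be parallel to it and \(\theta\) would be fibred. So all components are quasi-Fuchsian, by the theorem of Bonahon and Thurston (see \cite{AFW15}).

\subsection{The matrix}

We apply Kronecker's normal form to the linear relation \(L = L(W)\) on \(H_1(S;\Q)\). It writes \(L\) as the direct sum of the graph of an automorphism \(T\) of a subspace \(E\) and of blocks of the following kind. A block has a basis \(e_1, \dots, e_m\), and its relation is spanned by the pairs \((e_i, e_{i+1})\), possibly together with \((0,e_1)\), \((e_m,0)\), or both.

For large \(n\), the domain of \(L^n\) is the direct sum of \(E\) and \(\{x \mid (x,0) \in L^n\}\). Since \(L^n\) is Lagrangian, the second summand is the orthogonal complement of the domain. So \(E\) is symplectic and \(T \in \Sp(E)\).

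By the Mayer--Vietoris sequence, the torsion submodule of \(H_1(N;\Q[t^{\pm1}])\) is that of the cokernel of
\[H_1(S;\Q)[t^{\pm1}] \to H_1(W;\Q)[t^{\pm1}], \quad x \mapsto t x^\inn - x^\out.\]
Each of the blocks above contributes a free module, possibly zero. Up to \(t \mapsto t^{-1}\), the order of the torsion submodule is therefore the characteristic polynomial of \(T\). It is divisible by \(D_q\), so \(h(T) \ge \vol(N)/\vol(M_0)\). \qed

\section{Proof of Lemma~\ref{lemma: gates}}
\label{section: gates}

In this section \(\Gamma = \pi_1 N\). We use the following consequence of Poincar\'e duality.
\begin{enumerate}
\item[(\(*\))] Let a closed oriented \(3\)-manifold \(N'\) be cut along a surface \(S''\). If \(x\) is orthogonal to the kernel of \(H_1(S'';\Q) \to H_1(N';\Q)\), then \(x^\inn = x^\out\).
\end{enumerate}
Indeed, \(\omega(x,\cdot)\) extends to a cohomology class of \(N'\). The dual \(2\)-cycle meets \(S''\) in \(\pm x\), and we cut it along \(S''\).

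Let \(S'\) be a disjoint union of copies of \(S\). Lift each component of \(S'\) to a plane in \(\HH^3\). Each plane has a positive and a negative disc at infinity. After moving the planes by elements of \(\Gamma\), we can apply Klein's combination theorem within the positive discs. The stabilisers then generate their free product \(G_0\). One component \(\Sigma\) of the conformal boundary of \(\HH^3/G_0\) is the connected sum of the components of \(S'\). The \(G_0\)-translates of the negative discs are pairwise disjoint, and they are disjoint from the preimage of \(\Sigma\).

To prove (2), let \(S'\) consist of two copies of \(\bar S\). By (G1) applied to \(G_0\), it embeds in a connected finite cover so that its first homology injects. By (\(*\)), the relation of the resulting piece is the identity. If the piece were disconnected, some component of \(S'\) would have its two sides in different components of the piece. Every class on this component would then vanish on both sides, which is impossible for a Lagrangian relation. The same construction proves (1) for \(v = 0\).

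For \(v \ne 0\), we enlarge \(G_0\) so as to impose one homological relation. As in \cite{Sun15, LS18}, the relation comes from a nearly geodesic surface with prescribed boundary.

Let \(\gamma\) be loxodromic with complex length \(\lambda\), and choose a coordinate in which \(\gamma(z) = e^\lambda z\). Here \(\lambda\) will have large real part and small imaginary part. A \emph{sector} of \(\gamma\) is a set
\[V = \{e^{t\lambda + i\alpha} \mid t \in \R,\ |\alpha - \alpha_0| < \pi/8\}.\]
Its \emph{central spiral} is given by \(\alpha = \alpha_0\), and its \emph{middle half} by \(|\alpha - \alpha_0| \le \pi/16\).

\begin{lemma} \label{lemma: curve}
Let \(c\) be a simple closed curve on \(\Sigma\). For every sufficiently small \(\varepsilon\) and all sufficiently large \(R\), there are a Klein combination \(G_1 < \Gamma\) of \(G_0\) with cyclic groups and an element \(\gamma \in G_1\) such that:
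\begin{itemize}
\item \(\gamma\) is homologous to \(c\) in \(G_1\), and its complex length is within \(\varepsilon\) of \(R\);
\item for some sector \(V\) of \(\gamma\), the annulus \(V/\langle\gamma\rangle\) embeds in the component \(\Sigma_1\) of the conformal boundary that is obtained by adding tubes to \(\Sigma\).
\end{itemize}
\end{lemma}

\begin{proof}
Isotope \(c\) to a \(C^1\) curve made of \(4g\) short circular arcs, with consecutive endpoints \(x_i\), \(i \in \Z/4g\Z\). Surround each arc by the open lens bounded by the two circular arcs that have the same endpoints and make an angle \(\pi/4\) with it. If the subdivision is fine enough, the lenses are embedded and pairwise disjoint. From now on, \(g\) is fixed.

Lift the \(x_i\) to \(\CC\), and let \(e_i \in \CC\) be the unit tangent vector of \(c\) at \(x_i\). Let \(\delta\) be small compared with \(\varepsilon\). By (G3), for all sufficiently small \(\rho > 0\) there are elements
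\[h_i(z) = x'_{i+2g} + \frac{\kappa_i}{z - x'_i}, \qquad \kappa_i = -\rho^2 e_i e_{i+2g}\,(1 + O(\delta)), \qquad i = 1, \dots, 2g,\]
of \(\Gamma\), where each \(x'_i\) is within \(\delta\) of \(x_i\). Move the endpoints of the arcs to the \(x'_i\). This perturbs the arcs and lenses by \(O(\delta)\), and the lenses remain disjoint.

The element \(h_i\) pairs the discs of radius \(|\kappa_i|^{1/2}\) about \(x'_i\) and \(x'_{i+2g}\). By Klein's theorem, \(G_0\) and the \(h_i\) generate their free product \(G_1\). The surface \(\Sigma_1\) is obtained by removing the discs from \(\Sigma\) and identifying their boundaries in pairs.

Define a loop \(\gamma\) on \(\Sigma_1\) as follows. Follow an arc to its end, pass through the tube there, continue along the arc that starts at the other end of the tube, and so on. Arc \(i\) is followed by arc \(i + 2g + 1\). As \(2g+1\) is prime to \(4g\), the loop runs once along every arc. It crosses every tube once in each direction, so it is homologous to \(c\) in \(G_1\).

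Lift \(\gamma\) to the sphere. For the \(k\)-th arc of the lift, choose a M\"obius coordinate \(w_k\) in which the arc is the positive ray from \(0\) to \(\infty\). We make these choices periodically and independently of \(\rho\). By the choice of the \(\kappa_i\), the change of coordinate from \(w_k\) to \(w_{k+1}\) has the form
\[w_{k+1} = \frac{\mu_k (w_k + O(1))}{1 + O(\rho^2)(w_k + O(1))}, \qquad \mu_k = m_k \rho^2 (1 + O(\delta)),\]
where the \(m_k\) are positive constants. Multiplying these matrices over one period shows that the complex length of \(\gamma\) is
\[-8g \log \rho - \sum \log m_k + O(\delta) + o(1) \quad \text{as } \rho \to 0.\]
For every large \(R\), we can thus choose \(\rho\) so that this number is within \(\varepsilon\) of \(R\).

The boundary circles crossed by the lift cut the complement of the fixed points of \(\gamma\) into annuli. The \(k\)-th annulus lies in \(\rho \lesssim |w_k| \lesssim \rho^{-1}\), whereas the fixed points satisfy \(|w_k| \lesssim \rho^2\) and \(|w_k| \gtrsim \rho^{-2}\). On this annulus, the coordinate that linearises \(\gamma\) is therefore a constant multiple of \((1 + o(1))w_k\). On the circle between two annuli, the arguments of \(w_k\) and \(w_{k+1}\) differ by \(O(\delta) + o(1)\).

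Let \(V\) be the sector whose central spiral passes through the midpoint of the first arc. This spiral turns by less than \(\varepsilon\) in one period. So, for small \(\varepsilon\), \(\delta\), and \(\rho\), the part of \(V\) in the \(k\)-th annulus satisfies \(|\arg w_k| < \pi/4\). It thus lies in the \(k\)-th lens and outside the discs. The lenses are disjoint, so \(V/\langle\gamma\rangle\) embeds in \(\Sigma_1\).
\end{proof}

\begin{lemma} \label{lemma: page}
Let \(\varepsilon\) be sufficiently small and let \(R\) be a sufficiently large even integer. Let \(\gamma \in \Gamma\) have complex length within \(\varepsilon\) of \(R\), and let \(V\) be a sector of \(\gamma\). Then \(\gamma, \gamma, \gamma^{-1}, \gamma^{-1}\) bound a compact oriented surface in \(N\) whose components are \(\pi_1\)-injective and have the following property. Attach to each boundary line of the universal cover of a component the corresponding translate of \(V\). The complements of these translates are pairwise disjoint.
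\end{lemma}

\begin{proof}
Theorem~\ref{theorem: LM}, applied to a geodesic and its reverse, provides pairs of pants with a prescribed cuff and foot. Attach a pair of pants to each of \(\gamma\) and \(\gamma^{-1}\), with a foot pointing towards the central spiral of \(V\). Attach further pants to all new cuffs, with shears within \(\varepsilon/R\) of \(1\), until there are \(n\) layers. The outer boundary is null-homologous. Take two copies of this surface and cap off their outer boundary by Theorem~\ref{theorem: LM}, again with matching feet. We obtain an \((R,\varepsilon)\)-surface with the required boundary. By the same theorem, it is part of a closed \((R,\varepsilon)\)-surface, so Theorem~\ref{theorem: KW} applies.

The cuffs are uniformly dense in the model. By the local-to-global principle for quasi-geodesics, the map in Theorem~\ref{theorem: KW} is a quasi-isometric embedding with uniform constants. In particular, the components are \(\pi_1\)-injective. For large \(n\), distinct boundary lines of the universal cover of a component are as far apart as we wish, since this holds in the model.

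Normalise the map at any frame on a boundary line. As \(\varepsilon \to 0\), it becomes close to the identity on large balls, uniformly in the frame. By the Morse lemma, its boundary values become uniformly close to the identity as well. In the model, the limit set of a component lies on one side of each boundary line. Hence, for small \(\varepsilon\), the limit set of the component lies in the closure of the middle half of each attached sector.

Let \(V_1\) and \(V_2\) be attached to distinct boundary lines, with endpoints \(0, \infty\) and \(a, b\), where \(|a| = 1\). Since \(a\) is in the middle half of \(V_1\), a disc of definite radius about \(a\) lies in \(V_1\). Since \(\infty\) is in the middle half of \(V_2\), the same argument in the coordinate \((z-a)/(z-b)\) shows that the complement of \(V_2\) lies within \(O(|a-b|)\) of \(a\). The lines are far apart, so \(|a - b|\) is small. Thus the complement of \(V_2\) lies in \(V_1\).
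\end{proof}

We can now prove (1). Let \(S'\) consist of \(k\) copies of \(S\), so that \(k\) copies of \(\bar S\) form four copies of \(S'\). Write \(v = (v', v', -v', -v')\). After scaling, \(v' \in H_1(S';\Q) = H_1(\Sigma;\Q)\) is represented by a simple closed curve \(c\). Apply Lemmas~\ref{lemma: curve} and~\ref{lemma: page}.

Take a component of the bounding surface that has non-empty boundary. Attach to each of its boundary curves the corresponding conjugate of \(G_1\). The translates of \(V\) under \(G_1/\langle\gamma\rangle\) are pairwise disjoint, and so are the complements of the sectors attached to the surface. By Maskit's combination theorem, the subgroup \(G < \Gamma\) generated by these groups is their amalgam along the boundary curves. The sectors avoid the negative discs of the adjacent copy of \(G_1\), so the same ping-pong shows that all \(G\)-translates of the negative discs are pairwise disjoint.

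The planes bounding these discs are lifts of the embedded surface \(S\), so their negative half-spaces are pairwise disjoint too. Thus every component of every copy of \(S'\) cuts off a product end of \(\HH^3/G\) on its negative side.

By the Mayer--Vietoris sequence, the kernel of the map from the homology of these copies of \(S'\) to \(H_1(G;\Q)\) is spanned by the corresponding signed sum of copies of \(v'\). This sum bounds a \(2\)-chain outside the product ends. By (G1), the surfaces and the chain embed in a finite cover of \(N\) whose group retracts onto \(G\).

Take the disjoint union of these covers over the components of the bounding surface, and cut it along the four copies of \(S'\). In the resulting piece, \(v^\inn = 0\). If \(x \in E^k\) is orthogonal to \(v\), then each of its four components is orthogonal to \(v'\), so \(x^\inn = x^\out\) by (\(*\)). In particular, \(v^\out = 0\). \qed

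\section{Proof of Lemma~\ref{lemma: cost}}
\label{section: cost}

\subsection{Rules for the cost}

We say that a piece \emph{realises} every relation contained in its own. Let \(U \subset E^k\) be Lagrangian. Composing the pieces of Lemma~\ref{lemma: gates}(1) over a basis of \(U\) realises \(U \times U\). Composing two such pieces realises \(U_1 \times U_2\) for any two Lagrangians.

Every \(g \in \Sp(E^k)\) can be written as \(\iota_2^{-1}\iota_1\), where \(\iota_1\) and \(\iota_2\) reverse the sign of \(\omega\). Their graphs \(U_1, U_2 \subset E^{2k}\) are Lagrangian. Realise \(U_1 \times U_2\) and glue the last \(k\) outputs to the last \(k\) inputs. The result realises \(\{(x,y) \mid \iota_1 x = \iota_2 y\}\). Hence \emph{every element of \(\Sp(E^k)\) is realised by some piece}.

The cost obeys the following rules.
\begin{enumerate}
\item[(R1)] Every square rational matrix has finite cost.
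\item[(R2)] The cost is subadditive under products and direct sums. Permutation matrices have cost zero.
\item[(R3)] If \(P = \left(\begin{smallmatrix} P_{11} & P_{12} \\ P_{21} & P_{22} \end{smallmatrix}\right)\) and \(1 - P_{22}\) is invertible, then
\[\cost\bigl(P_{11} + P_{12}(1 - P_{22})^{-1}P_{21}\bigr) \le \cost(P).\]
\item[(R4)] For fixed matrices \(A_0, A_1, A_2\) of suitable sizes, \(\cost(A_0 + A_1PA_2) \le \cost(P) + K\), where \(K\) does not depend on \(P\).
\end{enumerate}

Rule (R2) follows directly from~\eqref{eq: computes}. Invertible matrices have finite cost by the previous paragraph. The number \(0\) is computed by a piece realising \(U_1 \times U_2\) with \(e \in U_1\) and \(f \in U_2\). Together with (R2), this gives (R1).

For (R3), glue the outputs of the second block to its inputs. The matching conditions are \(\eta_2 = (P^t\eta)_2\) and \(x_2 = (Px + B\eta)_2\). They determine \(\eta_2\) and \(x_2\) from \(x_1\) and \(\eta_1\), and substituting the solution gives~\eqref{eq: computes} for the stated matrix.

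For (R4), compose the maps
\[(x,y) \mapsto (x, A_2x), \qquad (x,y) \mapsto (x, Py), \qquad (x,y) \mapsto (A_0x + A_1y, 0),\]
and remove the second block by (R3).

\subsection{An economical matrix}

Call an invertible rational matrix \(P\) \emph{economical} if \(\cost(P) < C\,h(P)\). The matrix \(T\) does not provide one directly, because it need not preserve a Lagrangian subspace. We first move its eigenvalues off the unit circle and then use the following fact, which is familiar from algebraic knot concordance (\cite{Lev69}).

\begin{lemma} \label{lemma: Levine}
If a rational symplectic matrix \(T_1\) has no eigenvalue of modulus one, then \(T_1^{\oplus 4}\) preserves a rational Lagrangian subspace.
\end{lemma}

\begin{proof}
Let \(I\) be a maximal invariant isotropic subspace for \(T_1\). It is enough to treat \(I^\perp/I\), which is an orthogonal sum of irreducible invariant subspaces. Each of these is a number field \(\Q(z)\) with the involution \(\bar z = z^{-1}\) and a form \(\operatorname{Tr}(\beta x \bar y)\).

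No conjugate of \(z\) has modulus one, so the norm form \(x\bar x\) is indefinite at every real place of the fixed field. By the Hasse--Minkowski theorem, the Hermitian form \(\sum_{i=1}^4 x_i\bar y_i\) is isotropic and splits off a hyperbolic plane. The complement has determinant \(-1\) modulo norms, so it is hyperbolic as well.
\end{proof}

\begin{lemma} \label{lemma: economical}
There is an economical matrix.
\end{lemma}

\begin{proof}
The matrix
\[T_1 = \frac13 \begin{pmatrix} 5 & 4 \\ 4 & 5 \end{pmatrix} \begin{pmatrix} T^m & 0 \\ 0 & 1 \end{pmatrix}\]
preserves the form \(\omega \oplus (-\omega)\) on \(E \oplus E\). After a fixed change of basis it lies in \(\Sp(E^2)\). It is realised by a piece of volume at most \(4m\vol(N) + K\), where \(K\) does not depend on \(m\).

Each eigenvalue \(\tau\) of \(T^m\) gives two eigenvalues of \(T_1\), namely the roots of
\[z^2 - \tfrac53(\tau + 1)z + \tau.\]
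Their product is \(\tau\), so \(h(T_1) \ge m\,h(T)\). If one root \(z\) has modulus one, then so do \(\tau = z(5 - 3z)/(3 - 5z)\) and the other root. In that case \(|\tau + 1| \le 6/5\). By Dirichlet's theorem, there are arbitrarily large \(m\) for which every \(\tau\) of modulus one satisfies \(|\tau - 1| < 1/2\). For these \(m\), Lemma~\ref{lemma: Levine} applies to \(T_1\).

Let \(T_2 \in \GL_b(\Q)\) be the restriction of \(T_1^{\oplus 4}\) to an invariant Lagrangian subspace of \(E^8\). Then \(h(T_2) = 2h(T_1) \ge 2m\,h(T)\). Choose an element of \(\Sp(E^b)\) that takes \(E_0^b\) to \(E^8 \oplus 0\) and \((\Q e)^b\) to this Lagrangian. Conjugating the \(n\)-th power of \(T_1^{\oplus4} \oplus 1\) by it gives
\[\cost(T_2^n) \le 4n\,(4m\vol(N) + K) + K',\]
where \(K'\) does not depend on \(n\). Take first \(m\) and then \(n\) large. Then \(\cost(T_2^n)/h(T_2^n)\) is less than \(9\vol(N)/h(T)\), which is at most \(C\).
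\end{proof}

\subsection{A table of digits}

The next lemma uses an old idea from circuit complexity (see \cite{Lup56}): all possible digits are computed once, and each later use of a digit costs a single addition.

\begin{lemma} \label{lemma: table}
Let \(P \in \GL_b(\Q)\) be economical, and let \(q\) be a common denominator of its entries. There are constants \(C' < C\) and \(K\), and finite sets \(\mathcal{V}_n \subset \Z[1/q]^b\) containing \(0\) and the standard basis, such that:
\begin{itemize}
\item \(|\mathcal{V}_n| \to \infty\) and \(|\mathcal{V}_{n+1}| \le K|\mathcal{V}_n|\);
\item every \(b \times b\) matrix with columns in \(\mathcal{V}_n - \mathcal{V}_n\) has cost at most \(C'\log|\mathcal{V}_n| + K\).
\end{itemize}
\end{lemma}

\begin{proof}
Let \(\kappa\) be the cost of the map \((y,z) \mapsto (y + z, z)\) on \(\Q^{2b}\). Replacing \(P\) by a power, we may assume that \(\cost(P) + \kappa \le C'h'\) for some \(C' < C\) and \(0 < h' < h(P)\). Take \(\mathcal{D}\) from (M3), add \(0\) and the standard basis to it, and put
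\[\mathcal{V}_n = \mathcal{D} + P\mathcal{D} + \dots + P^{n-1}\mathcal{D}.\]
A matrix with columns in \(\mathcal{V}_n - \mathcal{V}_n\) has the form \(Q = \sum_{i<n} P^iD_i\). Here each \(D_i\) belongs to the fixed finite set of matrices with columns in \(\mathcal{D} - \mathcal{D}\).

We use blocks of variables \(x, y \in \Q^b\), and one block \(z_D \in \Q^b\) for each matrix \(D\) in this set. First apply the fixed map
\[(x, y, (z_D)) \mapsto (0, 0, (Dx)).\]
Next, for \(i = n-1, \dots, 0\), replace \(y\) by \(Py + z_{D_i}\). By (R2), each of these steps costs at most \(\cost(P) + \kappa\), however many blocks there are. Finally, apply the fixed map \((x,y,(z_D)) \mapsto (y,0,0)\), and remove all blocks but the first by (R3). This computes \(Q\) at cost at most \(nC'h' + K \le C'\log|\mathcal{V}_n| + K\).
\end{proof}

\begin{lemma} \label{lemma: scalar}
There is \(\lambda \in \Q^*\) such that \(\lambda\) and \(\lambda^{-1}\) are both economical.
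\end{lemma}

\begin{proof}
Apply Lemma~\ref{lemma: table} to the matrix of Lemma~\ref{lemma: economical}, and choose a prime \(p\) not dividing \(q\). Let \(n_i\) be the largest number of values taken by the \(i\)-th coordinate on a subset of \(\mathcal{V}_n\) on which the first \(i-1\) coordinates are constant. Then \(|\mathcal{V}_n| \le n_1 \cdots n_b\).

There is a vector in \(\mathcal{V}_n - \mathcal{V}_n\) whose first \(i-1\) coordinates vanish and whose \(i\)-th coordinate is non-zero, with \(p\)-adic valuation at least \(\log_p n_i - 1\). If \(n_i \ge 2\), this follows from the pigeonhole principle. If \(n_i = 1\), we take the \(i\)-th basis vector. These vectors are the columns of an invertible lower triangular \(p\)-integral matrix \(Q\) with
\[v_p(\det (pQ)) \ge \log_p |\mathcal{V}_n|.\]

Let \(Z\) be the cyclic permutation matrix whose inverse sends the \(i\)-th basis vector to the \((i+1)\)-st. Let \(\Pi = \operatorname{diag}(1, \dots, 1, 0)\). We apply (R3) to \(pZQ\) so as to remove the first \(b-1\) coordinates. If \(Q'\) denotes the block of \(ZQ\) formed by these coordinates, the result is the number
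\[\lambda = \frac{\det(pZQ - \Pi)}{\det(pQ' - 1)}.\]
The denominator is a \(p\)-adic unit. The matrix \(Z^{-1}\Pi\) is strictly lower triangular, so the numerator is \(\pm\det(pQ)\). Hence \(\lambda \ne 0\) and
\[h(\lambda) \ge \log|\mathcal{V}_n|, \qquad \cost(\lambda) \le C'\log|\mathcal{V}_n| + K.\]
Rules (R3) and (R4), applied to \(\left(\begin{smallmatrix} 0 & 1 \\ 1 & 1-\lambda \end{smallmatrix}\right)\), give \(\cost(\lambda^{-1}) \le \cost(\lambda) + K\). The constants do not depend on \(n\), and \(C' < C\). So both numbers are economical for large \(n\).
\end{proof}

To finish the proof of Lemma~\ref{lemma: cost}, write \(\ell = \ell_1\ell_2\) with coprime factors, where \(\ell_1\) is prime to the denominator of \(\lambda\) and \(\ell_2\) is prime to its numerator. Apply Lemma~\ref{lemma: table} to \(\lambda\), and take the least \(n\) with \(|\mathcal{V}_n| > \ell_1\). Two distinct elements of \(\mathcal{V}_n\) are congruent modulo \(\ell_1\). Their positive difference \(w_1\) has numerator divisible by \(\ell_1\), and \(\cost(w_1) \le C\log\ell_1 + K\). The same argument with \(\lambda^{-1}\) gives \(w_2\). Rule (R4) now yields the bound for \(1 + jw_i\). \qed

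\end{document}
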